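\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}

\def\R{{\mathbb R}}
\def\PP{{\bf P}}
\def\EE{{\bf E}}
\def\U{{\cal U}}
\def\Det{\operatorname{Det}}

\begin{document}
\title{Couplings of Uniform Spanning Forests by a Monotone Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of Bowen's theorem that the wired and free uniform spanning forests have a monotone coupling invariant under any given residually amenable group of automorphisms. The proof uses no property of the group, so it applies to the full automorphism group of every connected locally finite graph.
\end{abstract}

\section{Introduction}

Throughout, $\Gamma$ is a connected locally finite graph and $E$ is its edge set. Exhaust $\Gamma$ by finite connected induced subgraphs and choose a uniform spanning tree in each. These trees converge in distribution to the Free Uniform Spanning Forest (FSF). If the vertices outside each subgraph are merged into one vertex instead of being deleted, the limit is the Wired Uniform Spanning Forest (WSF); see [Pe] and [BLPS]. A {\bf monotone coupling} of two probability measures on $2^E$ is the law of a pair $(\omega,\omega')$ that has these marginals and satisfies $\omega\subset\omega'$.

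WSF and FSF always have a monotone coupling ([BLPS], using [FM]), and [BLPS] asks whether it can be made invariant under automorphisms. For general invariant processes this can be impossible [Me]. Bowen's theorem [B, Theorem 4.1] states that there is a $G$-invariant monotone coupling of WSF and FSF whenever $G<Aut(\Gamma)$ is residually amenable in the compact-open topology. His argument defines two processes on each of a sequence of quotients of $\Gamma$, shows that their lifts approach the two forests, and averages couplings over amenable quotient groups. Lyons and Thom [LT] treat Cayley graphs of sofic groups, once through ultraproducts of von Neumann algebras and once through an explicit approximation of FSF on finite graphs. They also treat sofic unimodular random graphs. Each of these proofs moves the problem to other graphs and then needs an approximation theorem to return to $\Gamma$.

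Our proof stays on $\Gamma$ and needs no group theory, auxiliary graphs or averaging. We blur the state of each edge into a real number and push all of these numbers to the right by an ordinary differential equation. The coupling is monotone because the velocities are nonnegative, and it is invariant because solutions are unique. We quote three results. Two of them, the determinantal description of the forests and non-invariant stochastic domination, also underlie the earlier proofs. The third is the continuity equation in $\R^n$.

Since residual amenability is never used, we obtain invariance under all of $Aut(\Gamma)$. We have not found that statement in the literature.

The idea of observing a process through noise and getting equivariance from an infinite system of differential equations is due to Nam, Sly and Zhang [NSZ]. It is combined with a Lipschitz bound in the supremum norm in [OA], to show that FSF is a factor of IID. Following a path of densities by a flow is Moser's method [Mo], and truncating the cycle space by length appears in [LT]. What we add is a velocity field that is both Lipschitz and nonnegative.

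\section{Background on flows and cones}

We use the following classical fact (see [AGS, Proposition 8.1.8]). Let $V:[0,1]\times\R^n\to\R^n$ be bounded, continuous, and Lipschitz in $x$ uniformly in $t$. Let $\rho_t(x)$ be probability densities, continuous in $(t,x)$, such that
\begin{equation}\label{continuity}
\partial_t\rho_t+\operatorname{div}(\rho_tV)=0
\end{equation}
in the sense of distributions. Then the time-one map of $\dot X=V(t,X)$ carries $\rho_0\,dx$ to $\rho_1\,dx$.

For a finite set $B$, let $C_B$ be the set of polynomials in the variables $(y_e)_{e\in B}$ of the form
\begin{equation}\label{cone}
q=\sum_{e\in B}y_e\Big(\sum_{s\in\{\pm1\}^{B\setminus\{e\}}}\lambda_{e,s}\prod_{f\in B\setminus\{e\}}(1+s_fy_f)\Big),\qquad \lambda_{e,s}\ge0 .
\end{equation}
This is a finitely generated convex cone, so it is closed. For $q\in C_B$, let $\lambda(q)$ be the unique nonnegative solution of (\ref{cone}) of least Euclidean length, and let $\Lambda_eq$ be the corresponding polynomial in large parentheses. Thus
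$$q=\sum_{e\in B} y_e\,\Lambda_eq,$$
where $\Lambda_eq$ does not involve $y_e$ and is nonnegative on $[-1,1]^B$. By uniqueness, this decomposition commutes with multiplying $q$ by a positive constant and with renaming the variables. The next lemma is a standard fact about quadratic programs.

\begin{lem}\label{select}
The map $q\mapsto\lambda(q)$ is Lipschitz on $C_B$.
\end{lem}

\begin{proof}
Let $S$ be the support of $\lambda(q)$. Among all real solutions of (\ref{cone}) supported in $S$, the vector $\lambda(q)$ is a local minimum of length, and hence the global minimum. So $\lambda(q)=L_Sq$ for a linear map $L_S$ (a pseudoinverse) that depends only on $S$. There are finitely many $S$. It therefore suffices to show that $\lambda$ is continuous on every segment in $C_B$, for it is then piecewise affine there, with Lipschitz constant at most $\max_S\|L_S\|$.

The function $|\lambda(q)|$ is convex, so it is bounded and upper semicontinuous on the segment. If $q_n\to q$ along the segment, every limit point of $\lambda(q_n)$ is thus a nonnegative solution for $q$ of length at most $|\lambda(q)|$. By uniqueness it equals $\lambda(q)$.
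\end{proof}

\section{Background on Determinantal Probability Measures}

We work in the real Hilbert space $l^2(E)$ with standard basis $(\chi^e)$. A vector $y\in\R^E$ is also regarded as a diagonal matrix, and $\Det_B A$ denotes the principal minor of $A$ on a finite set $B$. For each self-adjoint operator $0\le Q\le I$ there is a unique probability measure $\PP^Q$ on $2^E$ with $\PP^Q(B\subset\omega)=\Det_BQ$ for all finite $B$ (see [L]). If $Q_n\to Q$ strongly then the minors converge, so $\PP^{Q_n}\to\PP^Q$ weak*.

Orient the edges of $\Gamma$ arbitrarily. The {\bf star} of a vertex is the sum of $\chi^e$ over its outgoing edges minus the sum over its incoming edges. A {\bf cycle} is the sum of $\pm\chi^e$ along a closed path, with signs recording the direction of travel. Stars and cycles span orthogonal closed subspaces $\bigstar$ and $\diamondsuit$. Write $P_\bigstar$ and $P_\diamondsuit$ for the orthogonal projections onto them. We need two facts.

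\begin{itemize}
\item[(A)] WSF has law $\PP^{P_\bigstar}$ and FSF has law $\PP^{I-P_\diamondsuit}$ ([BLPS, Theorem 7.8]).
\item[(B)] If $E$ is any finite set and $0\le Q\le Q'\le I$, then $\PP^Q$ and $\PP^{Q'}$ have a monotone coupling ([L], [BBL]; stated in this form in [LT, Theorem 2.1]).
\end{itemize}

It is convenient to use signs. Put $\sigma_e=1$ if $e\in\omega$ and $\sigma_e=-1$ otherwise. For $-I\le K\le I$, let $\mu_K$ be the law of $\sigma$ under $\PP^Q$, where $K=2Q-I$. For finite $E$, expansion in principal minors gives
\begin{equation}\label{generating}
\EE_{\mu_K}\prod_{e}(1+y_e\sigma_e)=\sum_{B\subset E}\Det_BQ\prod_{e\in B}2y_e\prod_{e\notin B}(1-y_e)=\Det(I+yK).
\end{equation}

\begin{lem}\label{positive}
Let $E$ be finite, let $-I\le K^-\le K^+\le I$, and suppose that $K^+-K^-$ vanishes outside $B\times B$. Fix $y_e\in[-1,1]$ for $e\notin B$. Then $\Det(I+yK^+)-\Det(I+yK^-)$, as a polynomial in $(y_e)_{e\in B}$, belongs to $C_B$.
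\end{lem}

\begin{proof}
By (B), couple $\sigma^-\le\sigma^+$ with laws $\mu_{K^-}$ and $\mu_{K^+}$. For $e\notin B$ the signs $\sigma_e^-$ and $\sigma_e^+$ have the same mean, so they are equal almost surely. Pass from $\sigma^-$ to $\sigma^+$ by raising one sign at a time. Raising the sign at $e\in B$ adds $2y_e\prod_{f\ne e}(1+y_f\sigma_f)$ to $\prod_f(1+y_f\sigma_f)$. This increment is in $C_B$, because its factors with $f\notin B$ are nonnegative constants. Sum the increments, take expectations, and use (\ref{generating}).
\end{proof}

\section{the theorem}

\begin{thm}\label{main}
On every connected locally finite graph $\Gamma$, WSF and FSF have a monotone coupling that is invariant under $Aut(\Gamma)$. In particular, it is invariant under every residually amenable $G<Aut(\Gamma)$.
\end{thm}

Write $\mu\preceq\mu'$ if $\mu$ and $\mu'$ have an $Aut(\Gamma)$-invariant monotone coupling. This relation passes to weak* limits, since the invariant probability measures on the compact space $\{(\omega,\omega'):\omega\subset\omega'\}$ form a weak* compact set.

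An automorphism $g$ acts on $l^2(E)$ by $U_g\chi^e=\pm\chi^{ge}$, where the sign records whether $g$ respects the chosen orientations. Call an operator {\bf invariant} if it commutes with every $U_g$, and {\bf sparse} if its rows have a bounded number of nonzero entries. The theorem is a limiting case of the following statement.

\begin{pro}\label{sparse}
Let $Q$ and $M$ be invariant self-adjoint operators such that $M$ is sparse and $0\le Q\le Q+M^2\le I$. Then $\PP^Q\preceq\PP^{Q+M^2}$.
\end{pro}

The plan is to split $M^2$ into rank one pieces with finite supports. Lemma \ref{positive} turns each piece into a nonnegative velocity field, and we flow along the sum of these fields.

For $t\in[0,1]$ put $K_t=2(Q+tM^2)-I$. For $j\in E$ put $v_j=\sqrt2\,M\chi^j$ and let $B_j$ be the support of $v_j$. For some $d<\infty$ and all $j$ and $e$,
\begin{equation}\label{data}
-I\le K_t=K_0+t\sum_jv_jv_j^T\le I,\qquad |B_j|\le d,\qquad \#\{j:e\in B_j\}\le d .
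\end{equation}
The construction and the two lemmas below use only (\ref{data}), which remains true when all matrices and vectors are restricted to a subset of $E$.

We first blur the signs. Fix $0<\epsilon<1$. Let $\phi$ be the probability density on $\R$ proportional to $\exp(-(1-\epsilon)\sqrt{u^2+\epsilon}\,)$, and let $a=-\phi'/\phi$. The function $a$ is odd and Lipschitz, and $|a|\le1-\epsilon$. Given $\sigma$ with law $\mu_{K_t}$, choose real numbers $x_e$ independently with densities $(1+\sigma_ea)\phi$. Let $\nu_t$ be the resulting law of $x\in\R^E$. The probability that $x_e$ has sign $\sigma_e$ is
\begin{equation}\label{noise}
\int_0^\infty(\phi-\phi')=\tfrac12+\phi(0),
\end{equation}
which tends to $1$ as $\epsilon\to0$ because $\phi(u)\to e^{-|u|}/2$.

Next we define the velocity at $(t,x)\in[0,1]\times\R^E$. Put
$$z_e=a(x_e),\qquad R=(I+zK_t)^{-1},\qquad K_j^-=K_t-t\,v_jv_j^T,\qquad K_j^+=K_j^-+v_jv_j^T .$$
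The inverse exists because $\|zK_t\|\le1-\epsilon$, and (\ref{data}) gives $K_0\le K_j^-\le K_j^+\le K_1$. Given $j$, let $y$ be obtained from $z$ by replacing the entries in $B_j$ with variables $y_e$. Define a polynomial in these variables by
\begin{equation}\label{q}
q_j=\Det_{B_j}\big[(I+yK_j^+)R\big]-\Det_{B_j}\big[(I+yK_j^-)R\big].
\end{equation}
We will see that $q_j\in C_{B_j}$. Granting this, evaluate $\Lambda_eq_j$ at $y=z$ and set
\begin{equation}\label{velocity}
V_e(t,x)=\sum_{j:\,e\in B_j}(\Lambda_eq_j)(z).
\end{equation}

We have $\|R\|\le1/\epsilon$. If $z'$ and $R'$ correspond to another point $x'$, then
$$\|R-R'\|=\|R(z'-z)K_tR'\|\le\epsilon^{-2}\operatorname{Lip}(a)\,\|x-x'\|_\infty .$$
The coefficients of $q_j$ are polynomials, depending only on $|B_j|$, in the entries of $R$ and $K_j^\pm R$ on $B_j\times B_j$. So by Lemma \ref{select} there is a constant $L=L(d,\epsilon)$ such that
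\begin{equation}\label{lipschitz}
0\le V_e(t,x)\le L,\qquad |V_e(t,x)-V_e(t,x')|\le L\,\|x-x'\|_\infty .
\end{equation}

\begin{lem}\label{finite}
Suppose that $E$ is finite. Then $q_j\in C_{B_j}$, and the time-one map of $\dot X=V(t,X)$ carries $\nu_0$ to $\nu_1$.
\end{lem}

\begin{proof}
By (\ref{generating}), $\nu_t$ has the positive density $\rho_t(x)=\psi(x)\Det(I+zK_t)$, where $\psi(x)=\prod_e\phi(x_e)$. Outside $B_j$ the rows of $I+yK_j^\pm$ are those of $I+zK_t$, so the corresponding rows of $(I+yK_j^\pm)R$ are those of $I$. The minors in (\ref{q}) therefore equal the full determinants, and
$$q_j=\frac{\Delta_j}{\Det(I+zK_t)},\qquad\text{where}\quad\Delta_j=\Det(I+yK_j^+)-\Det(I+yK_j^-).$$
By Lemma \ref{positive}, $\Delta_j$ and $q_j$ lie in $C_{B_j}$. Since $\Lambda_e$ commutes with positive scalars,
$$\rho_tV_e=\psi\sum_{j:\,e\in B_j}(\Lambda_e\Delta_j)(z).$$
This sum does not depend on $x_e$: the coefficients of $\Delta_j$ involve only the coordinates of $x$ outside $B_j$, and $\Lambda_e\Delta_j$ does not involve $y_e$. As $\partial\psi/\partial x_e=-z_e\psi$, we get
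$$\operatorname{div}(\rho_tV)=-\psi\sum_j\sum_{e\in B_j}z_e\,(\Lambda_e\Delta_j)(z)=-\psi\sum_j\Delta_j(z).$$
A determinant is affine along any rank one direction, so $\Delta_j(z)$ is the derivative of $K\mapsto\Det(I+zK)$ at $K_t$ in the direction $v_jv_j^T$. Hence $\partial_t\rho_t=\psi\sum_j\Delta_j(z)$. This proves (\ref{continuity}), and the lemma follows.
\end{proof}

\begin{lem}\label{infinite}
For any countable $E$ we have $q_j\in C_{B_j}$, and for every $x\in\R^E$ the system
\begin{equation}\label{ode}
X_e(t)=x_e+\int_0^tV_e(s,X(s))\,ds\qquad(e\in E,\ 0\le t\le1)
\end{equation}
has exactly one solution. The map $\Phi(x)=X(1)$ is Borel and carries $\nu_0$ to $\nu_1$.
\end{lem}

\begin{proof}
Take finite sets $E_n\nearrow E$ with coordinate projections $P_n$. Let $q_j^n$ and $V^n$ come from restricting the data (\ref{data}) to $E_n$, and put $V^n_e=0$ for $e\notin E_n$. Suppose that $x^n\to x$ coordinatewise, and put $z^n_e=a(x^n_e)$. The operators $z^nP_nK_tP_n$ have norm at most $1-\epsilon$ and converge strongly to $zK_t$. By the geometric series, $(I+z^nP_nK_tP_n)^{-1}\to R$ strongly. Also $P_nK_j^\pm P_n\to K_j^\pm$ strongly, and $B_j\subset E_n$ for large $n$. So $q_j^n$, computed at $(t,x^n)$, converges to $q_j$, computed at $(t,x)$. Since $C_{B_j}$ is closed and $\Lambda_e$ is continuous, we conclude that $q_j\in C_{B_j}$ and
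\begin{equation}\label{converge}
V_e^n(t,x^n)\to V_e(t,x).
\end{equation}

If $X$ and $X'$ both solve (\ref{ode}), then by (\ref{lipschitz}) the function $\delta(t)=\|X(t)-X'(t)\|_\infty$ satisfies $\delta\le L$ and $\delta(t)\le L\int_0^t\delta$. Gronwall's inequality gives $\delta=0$.

Let $X^n$ be the trajectory of $V^n$ that starts at $x$. Its coordinates are $L$-Lipschitz in $t$. By Arzel\`a--Ascoli and diagonalization, every subsequence of $(X^n)$ has a further subsequence along which each coordinate converges uniformly. By (\ref{converge}) and bounded convergence, the limit solves (\ref{ode}). So a solution exists, and by uniqueness the whole sequence $X^n(1)$ converges to $\Phi(x)$ coordinatewise. In particular $\Phi$ is Borel.

The blurred law built from the restricted data is the marginal of $\nu_t$ on $E_n$. So if $x$ has law $\nu_0$, Lemma \ref{finite} shows that the law of $X^n(1)$ agrees with $\nu_1$ on the coordinates in $E_n$. Letting $n\to\infty$, we see that $\Phi(x)$ has law $\nu_1$.
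\end{proof}

\begin{proof}[Proof of Proposition \ref{sparse}]
Let $g\in Aut(\Gamma)$ act on $\R^E$ by $(gx)_{ge}=x_e$. Since $U_gv_j=\pm v_{gj}$, conjugation by $U_g$ sends $K_j^\pm$ to $K_{gj}^\pm$. It also fixes $K_t$ and sends $R(t,x)$ to $R(t,gx)$. Conjugation by a signed permutation only relabels principal minors. Hence $\nu_0$ is invariant and $V(t,gx)=gV(t,x)$. By uniqueness of solutions, $\Phi(gx)=g\Phi(x)$. Moreover $\Phi(x)\ge x$, because $V\ge0$. So if $x$ has law $\nu_0$, the pair
$$\{e:x_e>0\}\ \subset\ \{e:\Phi(x)_e>0\}$$
has an invariant law. By Lemma \ref{infinite} and (\ref{noise}), its marginals tend weak* to $\PP^Q$ and $\PP^{Q+M^2}$ as $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\U_n$ consist of the stars of the vertices of degree at most $n$, and the cycles of length at most $n$ that visit only such vertices. The entries and support sizes of these vectors are bounded in terms of $n$, and so is the number of them that are nonzero at any one edge. Thus $A_n=\sum_{u\in\U_n}uu^T$ is bounded, positive semidefinite, sparse and invariant. For $m\ge1$ put
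$$M=\Big(I-\frac{A_n}{1+\|A_n\|}\Big)^m,\qquad Q=(I-M)P_\bigstar(I-M).$$
Both are invariant, $M$ is sparse, and $0\le M\le I$. Therefore
$$0\le Q\le Q+M^2\le(I-M)^2+M^2\le I,$$
and Proposition \ref{sparse} gives $\PP^Q\preceq\PP^{Q+M^2}$.

As $m\to\infty$, $M$ converges strongly to the projection onto $\ker A_n=\U_n^\perp$. As $n\to\infty$, these projections converge strongly to $I-P_\bigstar-P_\diamondsuit$, since the $\U_n$ increase to the set of all stars and cycles. In this iterated limit $Q\to P_\bigstar$ and $Q+M^2\to I-P_\diamondsuit$. The relation $\preceq$ survives both limits, and (A) completes the proof.
\end{proof}

\section{remarks and speculations}

\begin{enumerate}

\item The statement in [B] does not require $G$ to be closed, and in that generality it is equivalent to Theorem \ref{main}. Indeed, given $\Gamma$, map a countable free group $F$ onto a dense subgroup of $Aut(\Gamma)$. Choose finite index normal subgroups $F=N_0>N_1>\cdots$ with trivial intersection. Let $T$ be the rooted tree of their cosets, subdivided level by level so as to be recurrent. Form $\Gamma'$ by attaching a copy of $T$, by its root, to each vertex of $\Gamma$.

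The group $F$ acts faithfully on $\Gamma'$ by $g(v,w)=(gv,gw)$. Each $N_k$ contains a vertex stabilizer and so is open. Hence $F$ is residually finite in the compact-open topology. There are no new cycles in $\Gamma'$, and recurrence gives $\chi^e\in\bigstar$ for each new edge $e$. So the forests of $\Gamma'$ restrict to those of $\Gamma$. An $F$-invariant coupling on $\Gamma'$ thus restricts to a coupling on $\Gamma$ that is invariant under a dense subgroup, and therefore under $Aut(\Gamma)$.

\item The map $\Phi$ is canonical once $\epsilon$, $m$ and $n$ are fixed, but the final coupling is obtained as a limit point. Do these couplings converge? Can a monotone coupling of WSF and FSF be chosen to be a factor of IID, as FSF itself is by [OA]?

\end{enumerate}

\begin{thebibliography}{BLPS}

\bibitem[AGS]{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, \textit{Gradient Flows in Metric Spaces and in the Space of Probability Measures}, 2nd ed., Birkh\"auser, Basel, 2008.

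\bibitem[B]{B} L. Bowen, \textit{Couplings of uniform spanning forests}, Proc. Amer. Math. Soc. 132 (2004), 2151--2158. References are to arXiv:math/0301291.

\bibitem[BBL]{BBL} J. Borcea, P. Br\"and\'en and T. M. Liggett, \textit{Negative dependence and the geometry of polynomials}, J. Amer. Math. Soc. 22 (2009), 521--567.

\bibitem[BLPS]{BLPS} I. Benjamini, R. Lyons, Y. Peres and O. Schramm, \textit{Uniform spanning forests}, Ann. Probab. 29 (2001), 1--65.

\bibitem[FM]{FM} T. Feder and M. Mihail, \textit{Balanced matroids}, Proc. 24th Annual ACM Sympos. Theory of Computing (1992), 26--38.

\bibitem[L]{L} R. Lyons, \textit{Determinantal probability measures}, Publ. Math. Inst. Hautes \'Etudes Sci. 98 (2003), 167--212.

\bibitem[LT]{LT} R. Lyons and A. Thom, \textit{Invariant coupling of determinantal measures on sofic groups}, Ergodic Theory Dynam. Systems 36 (2016), 574--607. References are to arXiv:1402.0969.

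\bibitem[Me]{Me} P. Mester, \textit{Invariant monotone coupling need not exist}, Ann. Probab. 41 (2013), 1180--1190.

\bibitem[Mo]{Mo} J. Moser, \textit{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965), 286--294.

\bibitem[NSZ]{NSZ} D. Nam, A. Sly and L. Zhang, \textit{Ising model on trees and factors of IID}, Comm. Math. Phys. 389 (2022), 1009--1046.

\bibitem[OA]{OA} OpenAI, \textit{The free uniform spanning forest is a factor of IID}, preprint, September 2026, github.com/openai/math.

\bibitem[Pe]{Pe} R. Pemantle, \textit{Choosing a spanning tree for the integer lattice uniformly}, Ann. Probab. 19 (1991), 1559--1574.

\end{thebibliography}
\end{document}
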